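# A power-saving remainder in the Weyl law for the volume spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weyl law for the widths of mod 2 $k$-cycles holds with a power-saving remainder on every compact Riemannian $n$-manifold, for all $1\le k<n$. For hypersurfaces in a rectangular box or a flat torus of any dimension, the remainder is bounded. As an application, minimal hypersurfaces equidistribute at a polynomial rate after a polynomially small change of metric. The main new tool is a doubling inequality, which reverses the Lusternik–Schnirelmann inequality up to a boundary term.

## 1. Introduction

Fix $1\le k<n$ and put $m=n-k$. Let $\omega_p(M)$ be the $p$-width of mod 2 relative $k$-cycles in a compact connected Riemannian $n$-manifold $M$. Gromov [Gr] and Guth [Gu] showed that it grows like $p^{m/n}$. Gromov conjectured the Weyl law
$$\mathcal R_p(M):=\omega_p(M)-a\operatorname{Vol}(M)^{k/n}p^{m/n}=o(p^{m/n}),\qquad a=a(n,k)>0. \tag{1.1}$$
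Liokumovich, Marques and Neves [LMN] proved it for $k=n-1$, and for all $k$ in Euclidean domains such as boxes. Guth and Liokumovich [GL] proved it for $(n,k)=(3,1)$, Staffa [St] for $k=1$, and recently Wu [Wu] for all $k$.

These results give no rate of convergence. The constant $a$ comes from a superadditivity argument, which does not say how fast the limit is approached, even for a cube. To my knowledge, the remainder has been estimated only for special surfaces whose widths are known exactly. Examples are the round sphere [CM], the hemisphere [MK], and flat 2-tori and their finite quotients [Su]. I know of no previous estimate for a general surface or for any manifold of dimension at least three.

Throughout, $\gamma=\frac{m-1}{n-1}$. Note that $\gamma<m/n$.

**Theorem A.** *For every rectangular box $Q\subset\mathbb R^n$, every flat torus $T^n$ and all $p\ge2$,*
$$-C_Q\,p^{\gamma}(\log p)^{2m-2}\le\mathcal R_p(Q)\le0,\qquad |\mathcal R_p(T)|\le C_T\,p^{\gamma}(\log p)^{2m-2}.$$
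*In particular, for hypersurfaces in these spaces,*
$$\omega_p=a(n,n-1)\operatorname{Vol}^{\frac{n-1}{n}}p^{1/n}+O(1).$$

**Theorem B.** *For every compact connected Riemannian $n$-manifold $M$, with or without boundary, and all $p\ge 2$,*
$$|\mathcal R_p(M)|\le C_M\,p^{\frac mn-\delta}(\log p)^{2m-1},\qquad \delta=\frac{2k}{n(2n+k-2)}.$$
*If $M$ is a closed flat manifold or a bounded Lipschitz domain in $\mathbb R^n$, then $|\mathcal R_p(M)|\le C_M\,p^\gamma(\log p)^{2m-1}$.*

For hypersurfaces, the two bounds in Theorem B are $O(p^{1/(3n)}\log p)$ and $O(\log p)$.

A bounded remainder has relative size $p^{-1/n}$, like the sharp remainder in the classical Weyl law. According to the expansion announced in [Su], $\mathcal R_p$ tends to a nonzero constant for a plane rectangle. I do not claim that the other exponents are optimal, and I do not determine $a(n,k)$.

Marques, Neves and Song [MNS] used (1.1) to prove generic equidistribution of minimal hypersurfaces. Theorem B makes their perturbation argument effective.

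**Corollary C.** *Let $(M^n,g)$ be closed and connected, $3\le n\le7$, and let $l\ge2$. There is $c=c(n,l)>0$ with the following property. For every large $\Lambda$ there are a smooth conformal metric $g'$ with $\|g'-g\|_{C^l}\le\Lambda^{-c}$, finitely many closed embedded $g'$-minimal hypersurfaces $\Sigma_j$ of area at most $\Lambda$, and weights $w_j\ge0$ with sum $1$, such that*
$$\Big|\sum_j \frac{w_j}{|\Sigma_j|}\int_{\Sigma_j}f-\frac1{\operatorname{Vol}M}\int_Mf\Big|\le\Lambda^{-c}$$
*for every 1-Lipschitz function $f$. All integrals are taken in the metric $g'$.*

**Method.** The doubling inequality (Theorem 5.2) says that two copies of a box $Q$, placed side by side, have $2p$-width at most $2\omega_p(Q)$ plus a boundary term. We put two independent members $z,z'$ of a $p$-sweepout in the two boxes. We add a few parameters that cut the boxes into slabs and exchange $z$ with $z'$ in some of the slabs. Then we divide by the symmetry that interchanges $z$ and $z'$ and complements the set of slabs. Steenrod's external square shows that the quotient is a $2p$-sweepout. Exchanging pieces preserves total mass, so the only cost is that of repairing the cuts.

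The cuts are repaired by an interpolation theorem with a purely additive error (Theorem 4.3). Localized families go back to [GL] and [St]. Wu [Wu] also glues with an arbitrary filling and then removes its mass by iteration, at the cost of a factor $1+\eta$. We avoid that factor by local mass minimization. The proofs do not use the theorems of these three papers, so they also give a new proof of (1.1) on manifolds.

## 2. Preliminaries

All coefficients are in $\mathbb Z_2$. Let $N$ be a closed connected Riemannian $n$-manifold. A *domain* $M\subset N$ is the closure of a connected Lipschitz open set; $M=N$ is allowed. Every space in Theorems A and B is a domain in some $N$. We place Euclidean domains in large flat tori. We write $A^t$ for the open $t$-neighbourhood of a set $A$.

Let $I_j(M)$ be the group of flat $j$-chains in $M$ with finite mass and finite boundary mass, and let $I_j(M,\partial M)=I_j(M)/I_j(\partial M)$. We use the standard theory [Fl], [Fe, 4.2.26]: slicing, compactness, the deformation theorem, the isoperimetric inequality, and the fact that $I_*(M,\partial M)$ computes $H_*(M,\partial M)$.

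A relative chain is determined by its part in the interior of $M$. Its mass $\mathbf M$, mass measure $\|\cdot\|$ and support refer to that part. Restriction to a subdomain $M'$ is a flat-continuous chain map: cut along a generic level just outside $M'$, and push the outer collar into $\partial M'$.

### Complexes of cycles

We use a notion of Almgren [Al] and Guth [Gu]. Let $X$ be a finite simplicial complex. A *complex of cycles* in $M$ over $X$ is a linear map
$$\Phi:C_j(X)\to I_{j+k}(M,\partial M)\quad(j\ge0),\qquad \partial\Phi=\Phi\partial .$$
In particular, $\Phi(v)$ is a $k$-cycle for each vertex $v$. The *class* $[\Phi]\in H^m(X)$ is the induced map $H_m(X)\to H_n(M,\partial M)=\mathbb Z_2$.

The class is unchanged by restriction to a subdomain, and by adding $\partial G+G\partial$ for any linear map $G$ of degree $k+1$. The relative homology of a box is concentrated in degree $n$, and we work over a field. Hence:

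**(H)** Two complexes of cycles in a box, over the same $X$ and with the same class, differ by some $\partial G+G\partial$.

The *moving set* of a simplex $\sigma$ is
$$\operatorname{Mov}_\Phi(\sigma)=\bigcup_{\alpha\subset\sigma,\ \dim\alpha\ge1}\operatorname{spt}\Phi(\alpha).$$
Outside this set, the cycles $\Phi(v)$ for $v\in\sigma$ all coincide.

### Widths

Let $F$ be a flat-continuous family of relative $k$-cycles over $X$. On a fine triangulation, the isoperimetric inequality gives, skeleton by skeleton, a complex of cycles with $\Phi(v)=F(v)$ and with $\Phi(\alpha)$ of small mass for $\dim\alpha\ge1$. This is Almgren's construction. The class $[\Phi]$ does not depend on the small fillings, or on flat-small changes of the $\Phi(v)$. It is the pullback $F^*\lambda$ of the fundamental class of the space of cycles.

The family has *no concentration of mass* if $\sup_{x,y}\|F(x)\|(B(y,\rho))\to0$ as $\rho\to0$. The width $\omega_p(M)$ is the infimum of $\sup_x\mathbf M(F(x))$ over such families with $(F^*\lambda)^p\neq0$. We put $\omega_0=0$. We use three known facts.

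**(W1)** The width $\omega_p$ is nondecreasing in $p$. It scales like $k$-volume, and an $L$-bilipschitz map changes it by a factor of at most $L^k$.

**(W2)** (Lusternik–Schnirelmann inequality [Gu, LMN]; see also [Wu, §3].) If $Q_i\subset M$ are bilipschitz images of boxes with disjoint interiors and $\sum p_i\le p$, then $\omega_p(M)\ge\sum\omega_{p_i}(Q_i)$.

**(W3)** [LMN] The law (1.1) holds for boxes.

Cutting a box $Q$ into $j^n$ equal boxes gives $\omega_{j^np}(Q)\ge j^m\omega_p(Q)$. Letting $j\to\infty$, we recover the known bound
$$\omega_p(Q)\le a\operatorname{Vol}(Q)^{k/n}p^{m/n}.\tag{2.1}$$

### Nets

Fix $s_0=s_0(N)\le1$ such that normal coordinates are 2-bilipschitz on all balls of radius $100s_0$. At a scale $s\le s_0$, choose a maximal $s$-separated set $\{y_i\}$ in $N$. The open balls $B(y_i,s)$ cover $N$. Colour the points with $\ell=\ell(n)$ colours so that points of the same colour are more than $10s$ apart. We do the same in a box, at any scale $s>0$.

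## 3. Localization

**Lemma 3.1.** *Let $\Phi$ be a complex of cycles in $N$ or in a box, over $X$ with $\dim X\le d$. There are a subdivision $X'$ and a complex $\Phi'$ over $X'$ with $[\Phi']=[\Phi]$ such that, whenever a simplex $\sigma'$ of $X'$ lies in a simplex $\sigma$ of $X$:*

1. *$\operatorname{Mov}_{\Phi'}(\sigma')$ is covered by $\ell(d+1)$ balls of radius $s$;*
2. *$\Phi'(v')=\Phi(v)$ outside $\operatorname{Mov}_\Phi(\sigma)$, for all vertices $v'\in\sigma'$ and $v\in\sigma$.*

*Proof.* We perform one step for each colour. Let $I$ be the set of indices of the current colour, and let $0$ be an extra index. Choose distinct numbers $\tau_i\in(0,\frac1{d+1})$ for $i\in I\cup\{0\}$. Order the vertices of $X$, and let $b_v$ be the barycentric coordinates. For $x\in X$, let $u_i(x)$ be the first vertex $v$ with $b_v(x)>\tau_i$.

Take a subdivision $X'$ on whose simplices every $b_v$ varies by less than $\min_{i\ne j}|\tau_i-\tau_j|$. Each $u_i$ defines a simplicial map $X'\to X$. It sends $\sigma'$ into $\sigma$, so it is homotopic to the identity. At most $d+1$ of the $b_v$ are nonzero on $\sigma'$, and each attains at most one of the values $\tau_i$ there. Hence at most $d+1$ of the maps $u_i$ are nonconstant on $\sigma'$.

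The prism operator $h_i$ satisfies $\partial h_i+h_i\partial=u_0+u_i$. For a simplex $\alpha\subset\sigma$ of $X'$, the chain $h_i\alpha$ is a sum of at most $d+1$ positive-dimensional faces of $\sigma$. For each $i\in I$ and each $\alpha$, choose a generic radius $\rho_{i\alpha}\in(s,2s)$, and put
$$G_i(\alpha)=\Phi(h_i\alpha)\llcorner B(y_i,\rho_{i\alpha}),\qquad \Phi'=\Phi u_0+\sum_{i\in I}(\partial G_i+G_i\partial).\tag{3.1}$$
Then $[\Phi']=[\Phi]$, property 2 holds, and $\operatorname{Mov}_{\Phi'}(\sigma')\subset\operatorname{Mov}_\Phi(\sigma)$.

In $B(y_i,s)$ we have $\Phi'=\Phi u_i$. If $u_i$ is constant on $\sigma'$, it kills all positive-dimensional faces of $\sigma'$, so $\operatorname{Mov}_{\Phi'}(\sigma')$ misses $B(y_i,s)$. Moving sets only shrink in later steps. After all $\ell$ steps, each moving set meets at most $\ell(d+1)$ of the covering balls. ∎

**Proposition 3.2.** *Let $Q$ be a box and $s,\varepsilon>0$. There is a complex of cycles $\Phi$ in $Q$, over some $X$ with $\dim X\le mp$, such that $[\Phi]^p\ne0$, every $\Phi(v)$ has mass at most $\omega_p(Q)+\varepsilon$, and every moving set is covered by $\ell(mp+1)$ balls of radius $s$.*

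*Proof.* Take $F$ with $(F^*\lambda)^p\ne0$ and with masses at most $L=\omega_p(Q)+\varepsilon/2$. Restricting to a skeleton, assume $\dim X\le mp$.

For measures, write $\mu\preceq_\eta\mu'$ if $\int\varphi\,d\mu\le\int\varphi\,d\mu'+\eta$ for all 1-Lipschitz $\varphi:Q\to[0,1]$. Call $\Phi$ *$\eta$-good* if:

- $\mathbf M(\Phi(\alpha))\le\eta$ whenever $\dim\alpha\ge1$;
- for each simplex $\sigma$ there is a measure $\mu_\sigma$ of total mass at most $L$ with $\|\Phi(v)\|\preceq_\eta\mu_\sigma$ for all $v\in\sigma$.

*There are $\eta$-good complexes of class $F^*\lambda$ for every $\eta>0$.* Weighted mass is lower semicontinuous, and the test functions form a compact set. So each $x_0\in X$ has arbitrarily small neighbourhoods $V(x_0)$ on which $\|F(x_0)\|\preceq_\eta\|F(x)\|$. Triangulate so finely that the closed star of each vertex $v$ lies in some $V(x_v)$. Put $\Phi(v)=F(x_v)$, extend by Almgren's construction, and take $\mu_\sigma=\|F(x)\|$ for any $x\in\sigma$.

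*For small $\eta$, a step (3.1) with suitable radii turns an $\eta$-good complex into a $C\sqrt\eta$-good one.* Here $C$ depends on $Q,p,s,L$, but not on $\eta$ or the triangulation. By the coarea inequality and averaging, choose $\rho_{i\alpha}$ so that the slice of $\Phi(h_i\alpha)$ has mass at most $C\eta$. If $\alpha=x$ is a vertex, require also that the shell of width $\sqrt\eta$ around the cutting sphere has $\|\Phi(u_0x)\|$-measure at most $C\sqrt\eta$.

For $\dim\alpha\ge1$, the chain $\partial\Phi(h_i\alpha)=\Phi(\partial h_i\alpha)$ has mass at most $C\eta$. Hence $\mathbf M(\Phi'(\alpha))\le C\eta$.

At a vertex $x$, up to the slices, $\Phi'(x)$ equals $\Phi(u_ix)$ in the $i$-th cutting ball and $\Phi(u_0x)$ outside these balls. Let $\varphi_i$ be an $\eta^{-1/2}$-Lipschitz cutoff equal to $1$ on the $i$-th ball and to $0$ beyond its shell, and put $\varphi_0=1-\sum_I\varphi_i$. For $x\in\sigma$ and every test function $\varphi$,
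$$\int\varphi\,d\|\Phi'(x)\|\le\sum_{i\in I\cup\{0\}}\int\varphi\varphi_i\,d\|\Phi(u_ix)\|+C\sqrt\eta\le\int\varphi\,d\mu_\sigma+C\sqrt\eta .$$
The last step uses that $\varphi\varphi_i/(1+\eta^{-1/2})$ is a test function. So we may take $\mu_{\sigma'}=\mu_\sigma$.

Now start with $\eta$ small enough and perform the $\ell$ steps of Lemma 3.1. Taking $\varphi=1$ gives the mass bound. ∎

## 4. Interpolation and gluing

In this section $s\le s_0$, and $C$ depends only on $n$. The first lemma is a version, valid up to the boundary, of the universal mass bound for minimizers mod 2 (compare Morgan [Mo]).

**Lemma 4.1.** *Let $U\subset N$ be a closed ball of radius $2s$. Let $z$ be a $k$-cycle with $\mathbf M(z+c)\ge\mathbf M(z)$ for every cycle $c$ supported in $U$. Then for all $y\in N$ and $0<\rho\le s$,*
$$\|z\|(B(y,\rho/2))\le C\big(\|z\|(B(y,\rho)\setminus U)+\rho^k\big).$$

*Proof.* We may assume that $B(y,\rho)$ meets $U$. Work in normal coordinates at the centre of $U$, and let $\pi:\mathbb R^n\to U$ be the nearest-point retraction. Put
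$$z_t=z\llcorner B(y,t),\qquad f(t)=\mathbf M(z_t),\qquad E=\|z\|(B(y,\rho)\setminus U).$$
For almost every $t<\rho$ we have $\mathbf M(\partial z_t)\le f'(t)$.

Given $0<\eta\le1$, deform $\partial z_t$ into the grid of mesh $\eta\rho$. The result bounds a cellular $k$-chain in a cube of side $C\rho$. That cube has at most $C\eta^{-n}$ cells, and each coefficient is $0$ or $1$. Thus $\partial z_t=\partial w$ with
$$\mathbf M(w)\le C(\eta\rho f'(t)+\eta^{-m}\rho^k).$$
Adding the cycle $\pi_\#(z_t+w)$ to $z$ removes $z_t\llcorner U$ and adds mass at most $C(E+\mathbf M(w))$. By minimality,
$$f(t)\le C_1\big(E+\eta\rho f'(t)+\eta^{-m}\rho^k\big).$$

If $f(\rho/2)\le4C_1(E+\rho^k)$, we are done. Otherwise, for $t\in(\rho/2,\rho)$ take $\eta^m=4C_1\rho^k/f(t)$. This gives $\rho f'\ge C^{-1}f\cdot(f/\rho^k)^{1/m}$. So the positive nonincreasing function $(f/\rho^k)^{-1/m}$ has derivative at most $-1/(C\rho)$ almost everywhere on $(\rho/2,\rho)$. Its value at $\rho/2$ is therefore at least $1/(2C)$, which proves the lemma. ∎

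Put $K=5\ell$.

**Lemma 4.2.** *One can assign to each $k$-cycle $z$ in $N$ a $(k+1)$-chain $G(z)$ so that, with $z^\sharp=z+\partial G(z)$:*

- (a) $\operatorname{spt}(G(z)+G(z'))\subset(\operatorname{spt}(z+z'))^{Ks}$;
- (b) $\|z^\sharp\|(A)\le\|z\|(A^{Ks})$ *for every Borel set $A$;*
- (c) $\|z^\sharp\|(B(y,s))\le Cs^k$ *for every $y$.*

*Proof.* Put $z_0=z$ and $U_i=\overline B(y_i,2s)$. In round $j=1,\dots,\ell$, for each ball $U_i$ of colour $j$, choose a cycle $c_i$ in $U_i$ minimizing $\mathbf M(z_{j-1}\llcorner U_i+c_i)$. A minimizer exists by compactness. Fix these choices once and for all, so that $c_i$ depends only on $z_{j-1}\llcorner U_i$. Let $z_j=z_{j-1}+\sum c_i$. Let $G(z)$ be the sum, over all rounds, of the cones over $c_i$ in $U_i$. Then $z^\sharp=z_\ell$.

Each round acts independently in disjoint balls of diameter at most $4s$, and increases the mass in none of them. This gives (a) and (b).

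We claim that $\|z_j\|(B(y,2^{-j}s))\le C_js^k$ whenever $y$ lies in a ball $B(y_i,s)$ of colour at most $j$. The ball $B=B(y,2^{1-j}s)$ meets at most one ball $U$ of round $j$, and $z_j$ is minimizing in $U$. If $y_i$ has colour $j$, then $B\subset U$. If it has a smaller colour, then by induction
$$\|z_j\|(B\setminus U)=\|z_{j-1}\|(B\setminus U)\le C_{j-1}s^k.$$
In both cases Lemma 4.1 gives the claim. If $B$ meets no such $U$, the claim is immediate by induction. The case $j=\ell$ gives (c). ∎

**Theorem 4.3 (Interpolation).** *Let $M\subset N$ be a domain. Let $\Phi$ be a complex of cycles in $N$ over $X$, with $\dim X\le d$ and $[\Phi]^p\ne0$, where $p\ge1$. Suppose that for each simplex $\sigma$ there is a closed set $J_\sigma$, covered by $D$ balls of radius $s$, such that*
$$\partial M\cup(\operatorname{Mov}_\Phi(\sigma)\cap M)\subset J_\sigma,\qquad \|\Phi(v)\|(M\setminus J_\sigma)\le L\quad(v\in\sigma).$$
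*Then $\omega_p(M)\le L+C(D+d)s^k$.*

Nothing is assumed about the mass inside $J_\sigma$.

*Proof.* **Step 1: shrinking the moving sets.** For a complex $\Psi$, define $\Psi^\sharp$ by
$$\Psi^\sharp(v)=\Psi(v)^\sharp,\qquad\Psi^\sharp([v,w])=\Psi([v,w])+G(\Psi(v))+G(\Psi(w)),$$
leaving higher simplices unchanged. This complex is chain homotopic to $\Psi$. By (a), its moving sets lie in the $Ks$-neighbourhoods of those of $\Psi$.

Let $s_j=2^{-j}s$ and $\Phi_{-1}=\Phi$. Put $\Phi_j=(\Phi_{j-1}')^\sharp$, applying Lemmas 3.1 and 4.2 at scale $s_j$. Then $[\Phi_j]=[\Phi]$, and each moving set of $\Phi_j$ is covered by $Cd$ balls of radius $s_j$. Set
$$L_j=\max_v\|\Phi_j(v)\|(M^{Ks_j}).$$

Let $v'$ be a vertex for $\Phi_j$, lying in a simplex $\sigma$ of the previous triangulation, and let $v$ be a vertex of $\sigma$. Put $J=J_\sigma$ if $j=0$, and $J=\operatorname{Mov}_{\Phi_{j-1}}(\sigma)$ if $j\ge1$.

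By (c), the mass of $\Phi_j(v')$ in $J^{Ks_j}$ is at most $CDs^k$ if $j=0$, and at most $Cds_j^k$ if $j\ge1$.

Now let $A=M^{Ks_j}\setminus J^{Ks_j}$. For $j\ge1$ we have $A^{Ks_j}\subset M^{Ks_{j-1}}\setminus J$. For $j=0$ we have $A^{Ks}\subset M\setminus J$, because a ball that meets $M$ and misses $\partial M$ lies in $M$. In both cases $\Phi'_{j-1}(v')=\Phi_{j-1}(v)$ on $A^{Ks_j}$. So (b) gives
$$L_0\le L+CDs^k,\qquad L_j\le L_{j-1}+Cds_j^k .$$
Since $k\ge1$, it follows that $L_j\le L+C(D+d)s^k$ for all $j$.

**Step 2: a continuous family.** Take $j$ large. Below, $C_d$ depends only on $n$ and $d$. Two intersecting closed balls lie in one ball whose radius is at most the sum of theirs. So, by induction on dimension, we can choose for each simplex $\sigma$ a finite union $U_\sigma$ of disjoint closed balls, of total radius at most $C_ds_j$, that contains $\operatorname{Mov}_{\Phi_j}(\sigma)$ and all $U_\alpha$ with $\alpha\subset\sigma$. By (c),
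$$\mathbf M(\Phi_j(v)+\Phi_j(w))\le C_ds_j^k\qquad(v,w\in\sigma).$$

Put $F(v)=\Phi_j(v)$ and extend over the skeleta as follows. Fix a vertex $v$ of $\sigma$. For $x\in\partial\sigma$, the cycle $F(x)+F(v)$ is supported in $U_\sigma$. Regard $\sigma$ as the cone over $\partial\sigma$, and put
$$F(\tau x)=F(v)+(h_\tau)_\#(F(x)+F(v)),\qquad 0\le\tau\le1,$$
where $h_\tau$ is the homothety of ratio $\tau$ in normal coordinates on each ball of $U_\sigma$.

Then $F$ is flat-continuous. On $\sigma$, the cycle $F(x)+F(v)$ is supported in $U_\sigma$ and has mass at most $C_ds_j^k$. Homotheties with $\tau\le\tau_0$ multiply mass by at most $C\tau_0^k$, and those with $\tau\ge\tau_0$ are uniformly bilipschitz. So, by induction, $F$ has no concentration of mass.

In Almgren's construction for $F$, we can take the small fillings over $\sigma$ inside $U_\sigma$. Summing over the subdivision gives a complex that differs from $\Phi_j$ by a chain map which vanishes on vertices and sends $\sigma$ into $I_*(U_\sigma)$. Since $H_i(U_\sigma)=0$ for $i\ge1$, this difference is null-homotopic, by induction on skeleta. Hence $F^*\lambda=[\Phi]$.

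Restricting $F$ to $M$ gives $\omega_p(M)\le L_j+C_ds_j^k$. Let $j\to\infty$. ∎

**Corollary 4.4 (Gluing).** *Let $e_i:Q_i\to M$ be finitely many Lipschitz maps of boxes. Assume they send the interiors diffeomorphically onto disjoint open sets $O_i\subset\operatorname{int}M$, and send the boundaries into $M\setminus\bigcup O_i$. Let $Z_i$ be complexes of cycles in $Q_i$, over the same $X$ with $\dim X\le d$, all of the same class $\zeta$, where $\zeta^p\ne0$. Regard $Z_i$ as lying in $O_i$.*

*Suppose that for each $\sigma$ there is a closed set $J_\sigma$, covered by $D$ balls of radius $s$, which contains $M\setminus\bigcup O_i$ and every $\operatorname{Mov}_{Z_i}(\sigma)$, and which satisfies $\sum_i\|Z_i(v)\|(O_i\setminus J_\sigma)\le L$ for $v\in\sigma$. Then $\omega_p(M)\le L+C(D+d)s^k$.*

*Proof.* Choose a cocycle $c$ representing $\zeta$. Put $\Psi(\alpha)=c(\alpha)[N]$ if $\dim\alpha=m$, and $\Psi(\alpha)=0$ otherwise. This is a complex of cycles of class $\zeta$. Define $\Psi_i$ in $Q_i$ in the same way.

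By (H), $Z_i+\Psi_i=\partial G_i+G_i\partial$. Represent each $G_i(\alpha)$ by a chain in $I_*(Q_i)$, and push it forward by $e_i$. Then $\Psi+\sum(\partial G_i+G_i\partial)$ is a complex in $N$ of class $\zeta$ that equals $Z_i$ on $O_i$. Apply Theorem 4.3. ∎

## 5. Doubling a sweepout

Two independent members of a sweepout can be glued only over a parameter space on which their classes agree. The next lemma lets us impose this condition.

**Lemma 5.1.** *Let $W$ be a finite complex, $\nu\in H^m(W)$ and $t\in H^1(W)$. Suppose that $t$ annihilates $\nu$ and all its iterated Steenrod squares. Let $d\ge m$ and $r=\lceil1+\log_2d\rceil^{2m-2}$. If $u\in H^d(W)$ satisfies $t^ru\ne0$, then there are a finite complex $Y$ with $\dim Y\le d$ and a map $\varphi:Y\to W$ such that $\varphi^*\nu=0$ and $\varphi^*u\ne0$.*

*Proof.* Let $W_\nu$ be the homotopy fibre of $\nu:W\to K(\mathbb Z_2,m)$. It suffices to show that $u$ is nonzero on $W_\nu$, since we can then take $Y$ to carry a $d$-cycle detecting $u$. So we show that $t^r$ kills the kernel of $H^d(W)\to H^d(W_\nu)$.

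If $m=1$, then $W_\nu$ is a double cover. By the Gysin sequence the kernel consists of multiples of $\nu$, so $t$ kills it.

Let $m\ge2$. By Serre [Se], $H^*(K(\mathbb Z_2,m))$ is a polynomial algebra on iterated squares $x_i$ of the fundamental class. There is one generator of degree $1+2^{h_1}+\dots+2^{h_{m-1}}$ for each sequence $h_1\ge\dots\ge h_{m-1}\ge0$. So the number $\kappa$ of generators of degree at most $d$ satisfies $\kappa^2\le r$.

We use the Eilenberg–Moore spectral sequence [Mc, Ch. 7]. It is a second-quadrant spectral sequence of algebras converging to $H^*(W_\nu)$. Its $E_2$ term is the homology of the Koszul algebra
$$H^*(W)\otimes\Lambda(e_1,e_2,\dots),\qquad de_i=\nu^*x_i,$$
where $e_i$ lies in column $-1$ and has total degree $\deg x_i-1\ge1$. The differential $d_j$ moves $j$ columns to the right. The pullback to $W_\nu$ is the edge map $H^*(W)\to E_\infty^{0,*}\subset H^*(W_\nu)$.

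Classes of $E_2$ in columns $0$ and $-1$ are permanent cycles. By hypothesis, each $te_i$ is a Koszul cycle. Hence, for any Koszul cycle $w=\sum_{|I|=j}w_Ie_I$, the element
$$t^jw=\sum_Iw_I\prod_{i\in I}(te_i)$$
is a permanent cycle.

Let $N_j$ be the kernel of $H^*(W)\to E_{j+1}^{0,*}$. The ideal $N_1$ is generated by the $\nu^*x_i$, so $tN_1=0$. For $j\ge2$, an element of $N_j$ equals $d_jw$ in $E_j$, with $w$ in column $-j$. Since $t^jd_jw=d_j(t^jw)=0$, we get $t^jN_j\subset N_{j-1}$.

In total degree $d-1$, only $\kappa$ of the $e_i$ can occur, so the columns beyond $-\kappa$ vanish. The kernel in degree $d$ therefore lies in $N_\kappa$. It is killed by $t^{1+2+\dots+\kappa}$, and hence by $t^r$. ∎

Put $r(p)=\lceil1+\log_2(2mp)\rceil^{2m-2}$. For hypersurfaces, $r(p)=1$.

**Theorem 5.2 (Doubling).** *Let $Q$ be a box, and let $Q^{(2)}$ be the union of two translates of $Q$ that share a face. If $p$ is divisible by a power of two $q>r(p)$, then*
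$$\omega_{2p}(Q^{(2)})\le2\,\omega_p(Q)+C_Q\,r(p)\,p^\gamma .$$

*Proof.* Let $T$ be the flat torus obtained by identifying opposite faces of $Q^{(2)}$. Any slightly smaller box embeds in $T$, so $\omega_{2p}(Q^{(2)})\le\omega_{2p}(T)$ by (W1) and (W2). We bound the latter width.

Put $r=r(p)$ and $s=s_0(T)p^{-1/(n-1)}$. Take $\Phi$ over $X$ from Proposition 3.2, with this $s$ and with $\varepsilon=1$. Let $\xi=[\Phi]$.

**Step 1: the parameter space.** Let
$$W=(X\times X\times S^r)\big/\big((x,x',\theta)\sim(x',x,-\theta)\big),$$
and let $t\in H^1(W)$ be the class of this double cover. It is pulled back from $\mathbb{RP}^r$, so $t^{r+1}=0$.

Steenrod's external square [SE] gives classes $P(u)\in H^{2j}(W)$ for $u\in H^j(X)$. They satisfy $P(uu')=P(u)P(u')$, and $P(u)$ lifts to $u\times u\times1$. If $u$ evaluates to $1$ on a cycle $z$, then $t^rP(u)$ evaluates to $1$ on the cycle $z\times z\times(\text{hemisphere})$ of $W$. Hence
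$$t^rP(\xi)^p=t^rP(\xi^p)\ne0.$$

Let $\nu\in H^m(W)$ be the transfer of $\xi\times1\times1$. Transfer commutes with Steenrod squares, and $t$ annihilates all transfers. So Lemma 5.1 gives $\varphi:Y\to W$ with
$$\dim Y\le2mp,\qquad\varphi^*\nu=0,\qquad\varphi^*P(\xi)^p\ne0 .$$

Let $\pi:\tilde Y\to Y$ be the induced double cover, with involution $\iota$. The lift of $\varphi$ has the form $(f,f\iota,\theta)$, where $\theta\iota=-\theta$. A homotopy of $f$ induces a homotopy of $\varphi$. So we may take the triangulation of $Y$ as fine as we like, and assume that $f$ is simplicial.

Consider the complexes $A=\Phi f_\#$ and $A'=A\iota_\#$ over $\tilde Y$. Their sum is $\iota$-invariant, so it descends to $Y$. Its class there is the transfer of $f^*\xi$, which is $\varphi^*\nu=0$. By (H),
$$A+A'=\partial H+H\partial,\qquad H\iota_\#=H .$$

**Step 2: exchanging slabs.** Write $Q=[0,w]\times Q'$. As in Hobby–Rice [HR], a point $\theta\in S^r$ cuts $[0,w]$ into consecutive intervals of lengths $w\theta_0^2,\dots,w\theta_r^2$. Let $S(\theta)\subset Q$ be the union of the slabs over the intervals with $\theta_i>0$. Let $\Gamma(\theta)$ be the union of the $r+2$ walls bounding the slabs. Away from these walls, $S(-\theta)$ is the complement of $S(\theta)$.

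Choose a point $x_\alpha$ in each simplex $\alpha$ of $\tilde Y$, with $x_{\iota\alpha}=\iota x_\alpha$. For one simplex of each pair $\{\alpha,\iota\alpha\}$, let $S_\alpha$ be $S(\theta(x_\alpha))$ with its walls moved slightly into generic position. Put $S_{\iota\alpha}=Q\setminus S_\alpha$. If the triangulation is fine and the moves are small, then
$$S_\alpha=S(\theta(x_\sigma))\quad\text{outside }\Gamma(\theta(x_\sigma))^s,\qquad\text{for all }\alpha\subset\sigma.\tag{5.1}$$

Define $G(\alpha)=H(\alpha)\llcorner S_\alpha$, so that $G\iota_\#=G+H$. Put
$$Z_1=A'+\partial G+G\partial,\qquad Z_2=A+\partial G+G\partial .$$
Then
$$Z_1\iota_\#=A+\partial G+G\partial+(A+A')=Z_1,$$
and likewise for $Z_2$. So both descend to complexes of cycles over $Y$. They have the same class $\zeta\in H^m(Y)$, because $Z_1+Z_2=\partial H+H\partial$ over $Y$.

**Step 3: $\zeta^{2p}\ne0$.** Over $\tilde Y$ we have $\pi^*\zeta=[A]=[A']$. Therefore
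$$\pi^*\varphi^*P(\xi)=[A][A']=\pi^*\zeta^2.$$
By the Gysin sequence, $\varphi^*P(\xi)=\zeta^2+(\varphi^*t)\,c$ for some class $c$. Since $q$ is a power of two and $t^q=0$, we get $\varphi^*P(\xi)^q=\zeta^{2q}$. As $q$ divides $p$,
$$\zeta^{2p}=\varphi^*P(\xi)^p\ne0 .$$

**Step 4: mass.** For a simplex $\sigma$ of $\tilde Y$, let $E_\sigma$ be the closure of
$$\partial Q\cup\Gamma(\theta(x_\sigma))^s\cup\operatorname{Mov}_A(\sigma)\cup\operatorname{Mov}_{A'}(\sigma).$$
It is covered by $C_Q(rs^{1-n}+p)\le C_Q'rp$ balls of radius $s$.

By (5.1), outside $E_\sigma$ and on all faces of $\sigma$, the pair $(Z_1,Z_2)$ equals $(A,A')$ in $S(\theta(x_\sigma))$ and equals $(A',A)$ in its complement. So $E_\sigma$ contains the moving sets of $Z_1$ and $Z_2$. Moreover, for $v\in\sigma$,
$$(\|Z_1(v)\|+\|Z_2(v)\|)(Q\setminus E_\sigma)\le\mathbf M(A(v))+\mathbf M(A'(v))\le2\omega_p(Q)+2 .$$

Place $Z_1$ and $Z_2$ in the two halves of $T$. Apply Corollary 4.4, taking for $J_\sigma$ the two copies of $E_\sigma$ associated with a lift of $\sigma$. We obtain
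$$\omega_{2p}(T)\le2\omega_p(Q)+2+C_Q\,rp\,s^k.$$
Since $ps^k\le p^\gamma$, the theorem follows. ∎

## 6. The remainder estimates

Put $\beta=\frac k{n-1}\in(0,1]$. Then
$$\gamma=1-\beta=\frac{m-\beta}{n}.$$

### Proof of Theorem A

The upper bound for boxes is (2.1). For the lower bound we may assume that $p$ is large. There is $C_2=C_2(n)$ with
$$r(2^jp)\le(1+j)^{2m-2}r(p)\le C_22^jr(p)\qquad(j\ge0).$$
Let $q$ be the least power of two exceeding $C_2r(p)$, and let $p'=q\lfloor p/q\rfloor$. Then Theorem 5.2 applies at every index $2^jp'$.

Doubling $Q$ once in each coordinate direction produces the dilate $2Q$, whose widths are $2^k$ times those of $Q$. With $p_j=2^{nj}p'$, this gives
$$\omega_{p_{j+1}}(Q)\le2^m\omega_{p_j}(Q)+C_Q(1+j)^{2m-2}r(p)\,(2^{nj}p)^\gamma .$$
Only $n$ fixed boxes are involved, so $C_Q$ does not depend on $j$. Divide by $2^{m(j+1)}$ and sum over $j$. The series converges because $m-n\gamma=\beta>0$. By (W3),
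$$a\operatorname{Vol}(Q)^{k/n}(p')^{m/n}=\lim_{j\to\infty}2^{-mj}\omega_{p_j}(Q)\le\omega_{p'}(Q)+C_Q\,r(p)p^\gamma .$$
Finally, $\omega_{p'}\le\omega_p$ and $p^{m/n}-(p')^{m/n}\le Cq\,p^{-k/n}\le C$. This proves the estimate for boxes.

Every flat torus $T$ has a box $Q$ as a fundamental domain, spanned by the Gram–Schmidt orthogonalization of a lattice basis. As before, $\omega_p(Q)\le\omega_p(T)$. Proposition 3.2 and Corollary 4.4, with $s=s_0p^{-1/(n-1)}$ and $D\le C_Tp$, give $\omega_p(T)\le\omega_p(Q)+C_Tp^\gamma$. ∎

### Proof of Theorem B

Regard $M$ as a domain in $N$, and assume that $p$ is large. Let $h\le s_0$ be a power of two, to be chosen so that $h^np$ is large. Let $s$ be the largest power of two with $s\le(hp)^{-1/(n-1)}$, and put $\varepsilon=(h^np)^{-\beta/n}$. Then
$$s/h\le\varepsilon,\qquad h^{-1}s^{1-n}\le Cp,\qquad ps^k\le h^{-\beta}p^\gamma=\varepsilon p^{m/n}.\tag{6.1}$$

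**Decomposition into cubes.** Cover $N$ by $O(h^{-n})$ balls $B(y_i,h)$. Let $\Gamma$ be the union of their boundaries and $\partial M$. For $t\le h$, the set $\Gamma$ is covered by $Ch^{-1}t^{1-n}$ balls of radius $t$. The disjoint open sets
$$D_i=(\operatorname{int}M\cap B(y_i,h))\setminus\bigcup_{j<i}\overline B(y_j,h)$$
cover $M\setminus\Gamma$, and their boundaries lie in $\Gamma$. Normal coordinates at $y_i$ are $(1+Ch^2)$-bilipschitz on $D_i$.

In these coordinates, take all maximal closed dyadic cubes in $D_i$ of side at least $s$. Their sides are at most $h$, and they cover $M\setminus\Gamma^{Cs}$. A cube of side $t$ lies in $\Gamma^{Ct}$, so
$$\#\{\text{cubes of side }t\}\le Ch^{-1}t^{1-n}.\tag{6.2}$$

We now arrange that the number of cubes of each side $t$ is a multiple of $(h/t)^{n-1}$. For $t=h,h/2,\dots,2s$ in turn, split fewer than $(h/t)^{n-1}$ cubes of side $t$ into cubes of side $t/2$. Then discard fewer than $(h/s)^{n-1}$ cubes of side $s$. The bound (6.2) persists.

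Call the resulting cubes $Q_j$ and their sides $t_j$. They have three properties.

1. Their total Euclidean volume is $V=\sum t_j^n=\operatorname{Vol}(M)(1+O(h^2+\varepsilon))$.
2. The complement in $M$ of their interiors is covered by $Cp\log p$ balls of radius $s$. This follows from (6.1) and (6.2), since there are $O(\log p)$ sizes.
3. Arranged in layers, they exactly tile a box $Q=[0,h]^{n-1}\times[0,w]$ of volume $V$.

**Lower bound.** By Theorem A, for all real $x$ with $0<x\le p$,
$$\omega_{\lfloor x\rfloor}([0,1]^n)\ge ax^{m/n}-C(\log p)^{2m-2}x^\gamma .$$
For $x<2$ this holds simply because $\gamma<m/n$. Take $x_j=pt_j^n/V$, and apply (W1) and (W2):
$$(1+Ch^2)\,\omega_p(M)\ge aV^{k/n}p^{m/n}-C(\log p)^{2m-2}p^\gamma\sum_jt_j^{\,n-\beta}.$$
By (6.2), $\sum_jt_j^{\,n-\beta}\le Ch^{-\beta}\log p$. So the last term is at most $C\varepsilon p^{m/n}(\log p)^{2m-1}$.

**Upper bound.** Apply Proposition 3.2 to the box $Q$ at scale $s$. By (2.1), we may take all vertex masses to be at most $aV^{k/n}p^{m/n}+1$. Restrict the complex to the cubes $Q_j$, and transplant the restrictions to $M$. They all have the same class.

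A ball of radius $s$ in $Q$ meets boundedly many cubes. So, for each simplex, the transplanted moving sets are covered by $Cp$ balls of radius $s$. Corollary 4.4, with $D\le Cp\log p$, and (6.1) give
$$\omega_p(M)\le(1+Ch^2)(aV^{k/n}p^{m/n}+1)+C\varepsilon p^{m/n}\log p .$$

**Conclusion.** Together, the two bounds give
$$|\mathcal R_p(M)|\le Cp^{m/n}\big(h^2+\varepsilon(\log p)^{2m-1}\big).$$
Take $h$ comparable to $p^{-\beta/(n(2+\beta))}$. Then $h^2$ and $\varepsilon$ are both comparable to $p^{-\delta}$, since $\delta=\frac{2\beta}{n(2+\beta)}$.

If $N$ is flat, normal coordinates are isometries and the terms $h^2$ are absent. We then keep $h$ fixed, so that $\varepsilon p^{m/n}=O(p^\gamma)$. ∎

For closed $M$, the constant in this proof depends only on $n$ and on bounds for the curvature, injectivity radius and volume. It is therefore uniform on a $C^2$-neighbourhood of a given metric.

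## 7. Proof of Corollary C

We follow the scheme of [MNS], with $k=n-1$, and use two known results.

- **Derivative formula** [MNS, Lemma 2]. A smooth embedding of a cube into the space of $C^q$ metrics, with $q$ large, has arbitrarily small smooth perturbations $t\mapsto\tilde g_t$ with the following property. At almost every $t$, the value and gradient of $\omega_p(\tilde g_t)$ are those of the area of a closed embedded $\tilde g_t$-minimal hypersurface with integer multiplicities and index at most $p$.
- **Compactness** [Sh]. Closed embedded minimal hypersurfaces of bounded area and index, for metrics converging in $C^q$, subconverge as varifolds to a closed embedded minimal hypersurface with multiplicities.

Let $p=\lfloor c_0\Lambda^n\rfloor$, with $c_0$ so small that $\omega_p\le\Lambda$ for all metrics near $g$. Put $\eta=p^{-1/(2n)}$, define $\rho$ by $\rho^{\,n/2+l+2}=\eta$, and let $\tau=\rho^{l+1}$.

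Choose a linearly independent smooth partition of unity $\varphi_1,\dots,\varphi_I$ with $I\le C\rho^{-n}$, bounded overlap, supports of diameter at most $C\rho$, and $\|\varphi_i\|_{C^l}\le C\rho^{-l}$. The metrics
$$g_t=e^{2\sum t_i\varphi_i}g,\qquad t\in[-\tau,\tau]^I,$$
satisfy $\|g_t-g\|_{C^l}\le C\rho$. Let $\tilde g_t$ be a small perturbation as above, and consider the Lipschitz function
$$u(t)=\tfrac1{n-1}\log\omega_p(\tilde g_t)-\tfrac1n\log\operatorname{Vol}(\tilde g_t).$$
For the unperturbed family, Theorem B bounds its oscillation by $Cp^{-2/(3n)}\log p$. So the oscillation of $u$ is at most $\eta$ when $p$ is large and the perturbation is small.

It follows that $u+2\eta|t|^2/\tau^2$ attains its minimum over $\{|t|\le\tau\}$ at an interior point $t_0$. The generalized gradient of $u$ at $t_0$ therefore contains a vector of length at most $4\eta/\tau$. By [Cl, Theorem 2.5.1], this vector is a convex combination of $I+1$ limits of gradients $\nabla u(t)$, taken at points $t\to t_0$ where the derivative formula holds. At such points,
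$$\partial_iu(t)=\int\varphi_i\,d(\mu_t-\mathrm{vol}_t)+o(1).$$
Here $\mu_t$ is the normalized area measure of the minimal hypersurface, $\mathrm{vol}_t$ is normalized volume, and $o(1)$ tends to zero with the perturbation.

Let the perturbation tend to zero with $p$ fixed, and apply compactness. We obtain a metric $g'=g_{t_*}$ and a convex combination $\mu$ of normalized area measures of $g'$-minimal hypersurfaces of area at most $\Lambda$, such that
$$\sum_i\Big|\int\varphi_i\,d(\mu-\mathrm{vol}_{t_*})\Big|\le\frac{4\sqrt I\,\eta}{\tau}\le C\rho .$$
After subtracting a constant, a 1-Lipschitz function is within $C\rho$ of a combination of the $\varphi_i$ with bounded coefficients. So its integral against $\mu-\mathrm{vol}_{t_*}$ is $O(\rho)$. Since $\rho$ is comparable to a fixed negative power of $\Lambda$, the corollary follows. ∎
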